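\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=0.9in]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathcal E}
\newcommand{\hh}{{\bf h}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{{\rm dist}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{On minimizers of the three-well Allen--Cahn system in $\R^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent\textsc{Abstract.} We classify the bounded entire minimizers in $\R^3$ of the Allen--Cahn system with three wells and equal surface tensions. Each one is constant, or one-dimensional, or has its interface at bounded distance from three half-planes meeting at $120^\circ$. In the last case it is two-dimensional, unless it connects different planar triple junctions along the common edge.

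For the standard quartic potential we show that the planar junction is unique. All bounded minimizers in $\R^3$ are then given by explicit formulas, and diffuse triple lines are smooth curves.

\tableofcontents

\section{Introduction}
\subsection{The Allen--Cahn system and its connection to minimal partitions}
A mixture of three phases is modelled by a map $u:\Omega\subset\R^n\to\R^m$ with energy
\[
\E(u,\Omega)=\int_\Omega e(u),\qquad e(u)=\tfrac12|\nabla u|^2+W(u),
\]
where $W\ge0$ has three zeros. Critical points solve the \emph{Allen--Cahn system} $\Delta u=DW(u)$. We call $u:\R^n\to\R^m$ a \emph{minimizer} if no compactly supported perturbation lowers its energy. The standard example of a potential is
\begin{equation}\label{quartic}
W(u)=|u|^4-\tfrac23\,{\rm Re}\,u^3-|u|^2+\tfrac23,\qquad u\in\C=\R^2,
\end{equation}
which vanishes at the powers of $\omega=e^{2\pi i/3}$. We assume no symmetry, only the following.
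\begin{itemize}
\item[(H1)] $W\ge0$ is smooth and vanishes exactly at $a_1,a_2,a_3$. Moreover $D^2W(a_i)>0$, and $DW(a)\cdot a>0$ for large $|a|$.
\item[(H2)] The least energy of a curve $\R\to\R^m$ from $a_i$ to $a_j\ne a_i$ is a number $\sigma$ independent of the pair. It is attained by a curve $U_{ij}$, unique up to translation, and $U_{ij}'$ spans the kernel of $-\frac{d^2}{dt^2}+D^2W(U_{ij})$ in $H^1(\R)$.
\end{itemize}
We fix the translations by requiring $\int t\,|U_{ij}'|^2\,dt=0$.

The link between this system and geometry has been developed in several stages:
\begin{itemize}
\item At large scales, minimizers converge to partitions of least perimeter \cite{Bal90}, and the diffuse interfaces converge uniformly \cite{AF15}. The singularities of such partitions in $\R^3$ were determined by Taylor \cite{Tay76}; see also \cite{Sim93}.
\item Entire solutions with junctions were first constructed in equivariant classes \cite{BGS96,GS08}; see \cite{AFS18}.
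\item In the plane, minimizers with a triple junction were obtained without symmetry by Alikakos--Geng \cite{AG24} and Sandier--Sternberg \cite{SS24}.
\item Geng showed that the interface of such a junction stays at bounded distance from three rays \cite{Gen24}. He recently classified the planar minimizers as constants, one-dimensional profiles and triple junctions \cite{Gen26}.
\end{itemize}

\subsection{The classification problem in space}
For the scalar equation, minimizers are one-dimensional when $n\le7$ \cite{Sav09,Wan17}. Rigidity is now known also for stable solutions, in $\R^3$ \cite{CFFFS26,LLW26a} and, under an energy bound, in higher dimensions \cite{FS25,LLW26b}. For three phases the corresponding problem in physical space reads:

\begin{question}\label{q}
Let $u:\R^3\to\R^m$ be a bounded minimizer in which all three phases are present at infinity. Is its blow-down unique? Does its interface stay at bounded distance from a cone? Is $u$ a function of two variables?
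\end{question}

To our knowledge this has been open for every potential, including \eqref{quartic}. The system has no maximum principle, and in general no Modica inequality or sharp monotonicity formula. Moreover, the planar junction is not known to be unique or nondegenerate in general, so one cannot perturb around it.

\subsection{Main result}
Write points of $\R^3$ as $z=(x,y)\in\R\times\R^2$. Let $e_1,e_2,e_3\in\R^2$ be unit vectors with sum zero, and let $n_i=e_i^\perp$ be their rotations by $\pi/2$. Let ${\bf Y}$ be the union of the half-planes $\{y=se_i,\ s\ge0\}$, with its three chambers labelled $1,2,3$. We denote by $U_i(t)$ the profile that crosses the $i$-th half-plane in the direction $n_i$.

\begin{theorem}[\textbf{Main result: Classification in $\R^3$}]\label{main}
Assume {\rm(H1)--(H2)} and let $u:\R^3\to\R^m$ be a bounded minimizer. After an isometry of $\R^3$, either $u\equiv a_i$, or $u=U_{ij}(x)$, or all of the following hold.
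\begin{itemize}
\item[(a)] $u$ converges to the corresponding wells exponentially in the distance to ${\bf Y}$, and
\[
|u(x,se_i+tn_i)-U_i(t)|\le Cs^{-3/8}\qquad\text{for all }x\in\R,\ s\ge1,\ |t|\le s.
\]
\item[(b)] $\int_{\R^3}|\partial_xu|^2<\infty$.
\item[(c)] Every sequence $x_k\to\pm\infty$ has a subsequence along which $u(x_k+\cdot\,,\cdot)$ converges locally to a planar minimizer $V(y)$ satisfying {\rm(a)}. If one $V$ occurs both at $+\infty$ and at $-\infty$, then $u(x,y)=V(y)$.
\end{itemize}
In particular, if the planar minimizing triple junction is unique up to isometries, then $u$ depends on at most two variables.
\end{theorem}

For the standard potential we prove this uniqueness, and the classification becomes explicit.

\begin{theorem}[\textbf{The quartic potential}]\label{explicit}
Let $W$ be given by \eqref{quartic}. Up to isometries of $\R^3$, the bounded minimizers $u:\R^3\to\C$ are exactly
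\[
\omega^j,\qquad \omega^j\Big(-\tfrac12+i\tfrac{\sqrt3}2\tanh\big(\sqrt{3/2}\,x\big)\Big),\qquad
V_*(y)=\frac{\sum_{l=0}^2\omega^l\,e^{\sqrt2\,y\cdot\omega^l}}{\sum_{l=0}^2e^{\sqrt2\,y\cdot\omega^l}},
\]
where $j\in\{0,1,2\}$ and the dot is the scalar product of $\R^2$.
\end{theorem}

\begin{corollary}[\textbf{Regularity of triple lines}]\label{lines}
Let $W$ be given by \eqref{quartic}, and let $u_\eps$ minimize $\int\frac\eps2|\nabla u|^2+\frac1\eps W(u)$ in $B_1\subset\R^3$, with $|u_\eps|\le\Lambda$. For $\eps\le\eps_0(\Lambda)$, the set $\{u_\eps=0\}\cap B_{1/2}$ is a smooth one-dimensional submanifold, possibly empty, with curvature $o(1/\eps)$.
\end{corollary}

\begin{remark}
Our strategy comes from the work of Florit-Simon and Serra \cite{FS25} on stable scalar solutions in $\R^4$. We take three ideas from it.
\begin{itemize}
\item Flatness at large scales holds uniformly in the center. One can therefore maximize a penalized excess over all centers and scales (compare \cite{CFFS25}, and the scaling method of \cite{Sim97}).
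\item At the selected ball one linearises \emph{across} the set where the solution has no usable description. Height is measured through moments of the energy density. Here that set surrounds the triple line.
\item Failure of two-dimensional symmetry is detected by a \emph{tangential} quantity, which is bounded by a height.
\end{itemize}
The tangential inequality of \cite{FS25} uses stability and the scalar structure. Ours comes from exchanging two minimizers. The Caccioppoli inequality of Section~\ref{sec:cacc} is in the tradition of De Giorgi's theory; see \cite{Wan17,DHP24} for diffuse versions. Exact junctions of the form $V_*$ are known in related field theories \cite{KS03,EKNS20}, where they are found by Bogomolny's method of completing squares.
\end{remark}

\begin{remark}
Theorem~\ref{main} answers the first two parts of Question~\ref{q}. It answers the third whenever the planar junction is unique. We expect that this condition cannot be dropped, since one dimension lower two distinct minimizing profiles can be joined by a minimizer \cite{ABG97,Sch02}, but we do not construct such an example. We do not treat unequal surface tensions or dimensions $n\ge4$.
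\end{remark}

\section{Previous results from the literature}
From now on $u:\R^3\to\R^m$ is a fixed bounded minimizer. Constants $C,c>0$ may depend on $W$ and $u$, but never on a center or a scale. We write $A\lesssim B$ for $A\le CB$, and $D_r(p)$ for discs in $\R^2$.

Fix $\delta_0>0$ so small that $W$ is uniformly convex in the $2\delta_0$-neighbourhood of each well. Set
\[
\Omega_i=\{|u-a_i|<\delta_0\},\qquad\Gamma=\R^3\setminus(\Omega_1\cup\Omega_2\cup\Omega_3).
\]

\begin{proposition}[\textbf{Basic estimates, \cite[Ch.~5]{AFS18}}]\label{basic}
We have $|\nabla u|\le C$ and $\E(u,B_r(z))\le Cr^2$ for all $z$ and $r$. In $\Omega_i$ we have $|u-a_i|+|\nabla u|\le Ce^{-c\,\dist(\cdot,\Gamma)}$.
\end{proposition}

A \emph{model} is a partition $\Sigma$ of $\R^3$ into labelled chambers, of one of three kinds:
\begin{itemize}
\item \emph{trivial}: a single chamber;
\item \emph{planar}: two half-spaces with different labels;
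\item \emph{triple}: an isometric copy of ${\bf Y}$.
\end{itemize}
We also write $\Sigma$ for the interface. It need not contain the origin.

\begin{proposition}[\textbf{Blow-downs, \cite{Bal90,AF15,Tay76}}]\label{blow}
Let $z_k\in\R^3$ and $r_k\to\infty$. There is a model $\Sigma$ such that, along a subsequence, $u(z_k+r_k\,\cdot)\to a_i$ locally uniformly in the chamber labelled $i$.
\end{proposition}
\begin{proof}
By \cite{Bal90} a subsequence converges in $L^1_{\rm loc}$ to a partition that locally minimizes the area of its interface. By the density estimate of \cite{AF15}, the convergence is locally uniform off that interface.

By \cite{Tay76}, the tangent cones of the interface, at its points and at infinity, are planes, copies of ${\bf Y}$, or tetrahedral cones. The last would require four labels, so the density at infinity is at most $3/2$. If some point has density $3/2$, the monotonicity formula shows that the interface is a cone about it. Otherwise the interface is a disjoint union of complete stable minimal surfaces. These are parallel planes \cite{FCS80}, and there is at most one.
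\end{proof}

\begin{lemma}[\textbf{Coercivity in $\R$, \cite{Sch02}; see also \cite[Ch.~9]{AFS18}}]\label{coer}
Let $U=U_{ij}$ and $v-U\in H^1(\R)$. Then
\[
\E(v,\R)-\sigma\ge c\min\Big\{1,\ \inf_{b\in\R}\|v-U(\cdot-b)\|_{H^1}^2\Big\}.
\]
\end{lemma}
The third well is harmless here. A minimizing sequence cannot split through it, because this would cost $2\sigma$.

\begin{lemma}[\textbf{Absorption, \cite[\S2.8]{Sim96}}]\label{abs}
For $q\ge0$ there is $\eta_0(q)>0$ with the following property. Let $X$ be a finite measure on $D_T$ such that
\[
r^qX(D_r(p))\le\eta_0\,r^qX(D_{2r}(p))+\gamma\qquad\text{whenever }D_{2r}(p)\subset D_T.
\]
Then $T^qX(D_{T/2})\le C(q)\gamma$.
\end{lemma}

We also use Lipschitz truncation \cite[\S6.6]{EG}. If $f_0$ is $C^1$ on a closed disc, there is $f$ with
\[
|\nabla f|\le C,\qquad\sup|f|\le\sup|f_0|,\qquad|\{f\ne f_0\}|\le C\int_{\{|\nabla f_0|>1\}}|\nabla f_0|.
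\]

\section{The core of the proof}
\subsection{Large-scale flatness}
\begin{definition}[\textbf{Height}]
We say that $u$ is \emph{$H$-close to $\Sigma$ in $A$} if, for each $i$, all points of $A$ in the chamber labelled $i$ and at distance more than $H$ from $\Sigma$ belong to $\Omega_i$. We let $\hh(z,r)\in[0,r]$ be the infimum of those $H$ for which $u$ is $H$-close to some model in $B_r(z)$.
\end{definition}

Proposition~\ref{blow} gives
\begin{equation}\label{flat}
\sup_{z\in\R^3}\hh(z,r)=o(r)\qquad\text{as }r\to\infty.
\end{equation}
If $u$ is $H$-close to two models in a ball, their labels agree there outside the $H$-neighbourhoods of the two interfaces. Elementary geometry then gives:

\begin{lemma}[\textbf{Comparison of models}]\label{comp}
Let $u$ be $H$-close to both $\Sigma$ and $\Sigma'$ in $B_r(z)$, with $H\le c_0r$ and $c_0$ small.
\begin{itemize}
\item[(i)] If $\Sigma$ is triple and its singular line meets $B_{3r/4}(z)$, then $\Sigma'$ is the image of $\Sigma$ under a rigid motion that moves the points of $B_r(z)$ by at most $CH$.
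\item[(ii)] If $\Sigma$ agrees in $B_r(z)$ with a planar model meeting $B_{r/4}(z)$, then $\Sigma'$ agrees in $B_{r/2}(z)$ with the image of that model under such a motion.
\end{itemize}
\end{lemma}

\subsection{Books and moments}
We regard a nontrivial model as a \emph{book} with $J\in\{2,3\}$ pages. Its \emph{spine} is the singular line if the model is triple, and any chosen line of the plane if it is planar. We use coordinates in which the spine is $\{y=0\}$ and the pages are $\{y=se_i,\ s\ge0\}$, so that $\sum_ie_i=0$. Near page $i$ we write $y=se_i+tn_i$ and $p=(x,s)$. The position of the diffuse interface is recorded by the moments
\[
m_i(p)=\frac1\sigma\int_{-s}^st\,e(u)\,dt,\qquad\bar m=\frac1J\sum_im_i.
\]
Extend $m_i-\bar m$ evenly and $\bar m$ oddly across $\{s=0\}$, and let $M_i:\R^2\to\R$ be the sum of the two extensions. Thus $M_i=m_i$ for $s>0$.

If $u$ is $H$-close to the book around a disc $D$ of radius $r\ge H\ge1$, Proposition~\ref{basic} gives
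\begin{equation}\label{L1}
\int_D|M_i|\lesssim Hr^2.
\end{equation}

\subsection{Overview of the argument}
The main point is Lemma~\ref{lin}: \emph{each $M_i$ is harmonic in the whole plane, up to an error that is essentially quadratic in the height.} This contains the minimal surface equation on the pages and both conditions at the junction. We test the stress tensor with a field that is infinitesimally rigid along the spine. As a result, all we need to know near the spine is the bound $\E(u,B_r)\lesssim r^2$.

This gives only weak information on the height. Selecting the center and the scale turns it into uniform information.

\begin{proposition}[\textbf{Slow growth of the height}]\label{slow}
For every $\eps\in(0,1)$ we have $\hh(z,r)\le C_\eps r^\eps$ for all $z\in\R^3$ and $r\ge1$.
\end{proposition}

The errors in the equation for $M_i$ now become summable over dyadic scales. The mean value property then locates the pages.

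\begin{proposition}[\textbf{Asymptotics along the pages}]\label{asy}
Suppose that $u$ is neither constant nor an isometric copy of some $U_{ij}(x)$. After an isometry, $u$ is $C$-close to ${\bf Y}$ in $\R^3$. Moreover, on each set $Q=\{|x-x_0|\le\rho,\ \rho\le s\le2\rho,\ |t|\le s\}$ with $\rho\ge1$,
\begin{equation}\label{asyeq}
\int_Q|u-U_i(t)|^2\lesssim\rho^{1/4},\qquad\sup_Q|u-U_i(t)|\lesssim\rho^{-3/8}.
\end{equation}
\end{proposition}

Finally, we bound the tangential energy by the distance from a planar minimizer. This distance is measured only on the transition region of a cutoff.

\begin{pro position}[\textbf{Tangential inequality}]\label{tan}
Let $V(y)$ be a bounded planar minimizer and $d=u-V$. Let $\chi:\R^3\to[0,1]$ be Lipschitz with compact support. Then
\[
\frac12\int_{\{\chi=1\}}|\partial_xu|^2\le\int|\nabla\chi|^2|d|^2+C\int\chi(1-\chi)|d|^3.
\]
\end{proposition}

We will use a cutoff shaped like a spindle, whose transition region meets the spine only at two tips. By \eqref{asyeq}, the right side is then bounded independently of the length of the spindle.

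\section{Key preliminary results}
\subsection{Excess and height on a page}\label{sec:cacc}
In this subsection the coordinates are $(p,t)\in\R^2\times\R$. We assume that $u$ is $H$-close in $B_{4T}$ to a planar model $\{t=0\}$, where $1\le H\le c_1T$ and $c_1$ is small. Let $U$ be the corresponding profile and $U_b=U(\cdot-b)$.

On $D_T\times\R$, let $\bar u$ be obtained by cutting $u$ off to the two wells in the region $T/2\le|t|\le T$. By Proposition~\ref{basic}, this changes the integrals below by $O(e^{-cT})$. Define
\[
\tau(p)=\int_\R|\nabla_p\bar u|^2dt,\qquad{\bf e}(p)=\E(\bar u(p,\cdot),\R)-\sigma\ge0,\qquad g=\tfrac\tau2+{\bf e},\qquad X(D)=\int_Dg.
\]
Then $\E(\bar u,D\times\R)=\sigma|D|+X(D)$.

\begin{lemma}[\textbf{Caccioppoli}]\label{cacc}
Let $\eta\in(0,\frac18)$, and let $D_{2r}\subset D_T$ be any disc with $r\ge H/\eta$. There is a Lipschitz function $f$ on $D_{2r}$ with $|f|\lesssim H$ such that $d=\bar u-U(t-f(p))$ satisfies
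\begin{equation}\label{lip}
\int_{D_{2r}}|\nabla f|^2\lesssim X(D_{2r}),\qquad\int_{D_{2r}}\|d(p,\cdot)\|^2_{H^1(\R)}\,dp\lesssim HX(D_{2r}).
\end{equation}
For every constant $b$ with $|b|\lesssim H$,
\begin{equation}\label{cac}
X(D_r)\lesssim\eta X(D_{2r})+\frac1{(\eta r)^2}\int_{D_{3r/2}}|f-b|^2+e^{-cT},
\end{equation}
with constants independent of $\eta$. Consequently,
\begin{equation}\label{XH}
X(D_{T/2})\lesssim H^2.
\end{equation}
\end{lemma}
\begin{proof}
\textbf{Step 1.} Construction of $f$.\\
Let $\Phi:\R^m\to\R$ be smooth and constant on the $\delta_0$-ball around each well, with $\Phi(U(-\infty))=1$ and $\Phi(U(+\infty))=0$. Put
\[
f_0(p)=\int_\R\big[\Phi(\bar u(p,t))-\Phi(U(t))\big]\,dt.
\]
Then $|f_0|\lesssim H$. Since $|D\Phi|^2\lesssim W$ on bounded sets,
\[
|\nabla f_0|\lesssim(\sigma+{\bf e})^{1/2}\tau^{1/2}\lesssim g^{1/2}+g.
\]
If ${\bf e}(p)$ is below a small constant $\lambda$, Lemma~\ref{coer} gives $b$ with $\|\bar u(p,\cdot)-U_b\|^2_{H^1}\lesssim{\bf e}(p)$. The functional defining $f_0$ equals $b$ at $U_b$, and it is Lipschitz near $U_b$. Hence the same bound holds with $f_0(p)$ in place of $b$.

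Let $f$ be the Lipschitz truncation of $f_0$. The set $\{f\ne f_0\}\cup\{{\bf e}\ge\lambda\}$ has measure $\lesssim X(D_{2r})$. Off this set, $|\nabla f|^2+\|d\|_{H^1}^2\lesssim g$ almost everywhere. On it, $|\nabla f|\lesssim1$, and $\|d\|^2_{H^1}\lesssim H$ by Proposition~\ref{basic}. This proves \eqref{lip}, and also $\int_{D_{2r}\times\R}|\nabla_pd|^2\lesssim X(D_{2r})$.

\textbf{Step 2.} A competitor.\\
Place the origin at the center of the disc and let $\rho\in(\frac54r,\frac32r)$. Let $\zeta_1,\zeta_2$ be radial cutoffs that increase from $0$ to $1$ across the annuli
\[
A_1=\{\rho-1<|p|<\rho\},\qquad A_2=\{\rho-1-\eta r<|p|<\rho-1\},
\]
respectively. Set $\tilde f=b+\zeta_2(f-b)$ and $w=U(t-\tilde f)+\zeta_1d$. Then $w=\bar u$ for $|p|\ge\rho$.

On $D_{\rho-1}\times\R$ the energy of $w$ is $\sigma|D_{\rho-1}|+\frac\sigma2\int|\nabla\tilde f|^2$. On $A_1$, since $U_f$ is critical, the energy of a slice of $w$ exceeds $\sigma$ by $O(\|d\|_{H^1}^2)$. After cutting off the tails in $t$, minimality gives
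\[
X(D_\rho)\lesssim\int_{A_2}\Big(|\nabla f|^2+\frac{|f-b|^2}{(\eta r)^2}\Big)+\int_{A_1}\big(\|d\|^2_{H^1}+\|\nabla_pd\|^2_{L^2}+|\nabla f|^2\big)+e^{-cT}.
\]
Averaging in $\rho$ and using $H/r\le\eta$ yields \eqref{cac}.

\textbf{Step 3.} Absorption.\\
For a small fixed $\eta$ and $b=0$, \eqref{cac} gives $X(D_r)\le\eta_0X(D_{2r})+CH^2$. For $r<H/\eta$ this also holds, by Proposition~\ref{basic}. Lemma~\ref{abs} gives \eqref{XH}.
\end{proof}

\subsection{The linearised equation}
\begin{lemma}[\textbf{The moments are almost harmonic}]\label{lin}
Let $p_0=(x_0,s_0)\in\R^2$ and $1\le H\le c_1R$. Suppose that $u$ is $H$-close to a book in the ball of radius $100(R+|s_0|)$ centered at the point $(x_0,0)$ of the spine. Let $\varphi\in C_c^\infty(D_R(p_0))$ satisfy $|D^l\varphi|\le R^{-l}$ for $0\le l\le3$. Then
\[
\Big|\int_{\R^2}M_i\,\Delta\varphi\Big|\lesssim\frac{H^2}R\log\frac RH.
\]
\end{lemma}
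\begin{proof}
\textbf{Step 1.} Test functions on the pages.\\
Let $\varphi^\pm(x,s)=\varphi(x,s)\pm\varphi(x,-s)$ and $\varphi_j=(\delta_{ij}-\frac1J)\varphi^++\frac1J\varphi^-$. Then
\[
\int_{\R^2}M_i\Delta\varphi=\sum_j\int_{\{s>0\}}m_j\Delta\varphi_j.
\]
On $\{s=0\}$ the $\varphi_j$ have sum zero and equal normal derivatives. Hence there are $\xi:\R\to\R^2$ and $\kappa:\R\to\R$, depending linearly on $\varphi$, such that
\begin{equation}\label{match}
\varphi_j(x,0)=\xi(x)\cdot n_j,\qquad\partial_s\varphi_j(x,0)=\kappa(x).
\end{equation}
The stress tensor $S=e(u)I-\nabla u\otimes\nabla u$ is symmetric and divergence free. So $\int S:\nabla^{\rm sym}Z=0$ for every compactly supported Lipschitz vector field $Z$.

\textbf{Step 2.} The vector field.\\
Assume for now that $|s_0|\le10R$. Let $\psi$ be a cutoff equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and let $e_x$ be the direction of the spine. We use the displacement fields of the classical theories of beams and plates:
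\begin{gather*}
Z_0=\xi+\kappa\,y^\perp-(y\cdot\xi')\,e_x,\\
Z_j=\varphi_jn_j-t\,\nabla_p\varphi_j+Y_j,\qquad Y_j=\psi(s/R)\big[(\xi\cdot e_j)\,e_j-s\,(\xi'\cdot e_j)\,e_x\big].
\end{gather*}
Here $\nabla_p\varphi_j=\partial_x\varphi_j\,e_x+\partial_s\varphi_j\,e_j$. By differentiation, $|\nabla^{\rm sym}Z_0|+|\nabla^{\rm sym}Y_j|\lesssim|y|/R^2$. By \eqref{match},
\[
|Z_j-Z_0|\lesssim|y|^2/R^2,\qquad|\nabla(Z_j-Z_0)|\lesssim|y|/R^2.
\]
Take $0$-homogeneous cutoffs $\chi_j(y)$ with disjoint supports in $\{s>0\}$, and with $\chi_j=1$ on the sector $\Xi_j=\{|t|\le s\}$ of page $j$. Set
\[
Z=\psi\Big(\frac{|y|}{20R}\Big)\Big[Z_0+\sum_j\chi_j(Z_j-Z_0)\Big].
\]
Then $|\nabla^{\rm sym}Z|\lesssim|y|/R^2$ everywhere, and $Z=Z_j$ on $\Xi_j$. On $\Xi_j$, the components of $\nabla^{\rm sym}Z$ involving the direction $n_j$ vanish identically. The remaining ones are $-tD^2\varphi_j+\nabla^{\rm sym}Y_j$.

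\textbf{Step 3.} The estimate.\\
Fix a large constant $K$. The tube $\{|y|\le2KH,\ |x-x_0|\le R\}$ carries energy $\lesssim HR$. It therefore contributes $O(H^2/R)$ to $\int S:\nabla Z$. By \eqref{L1}, the strips $\{s\le KH\}$ contribute the same order to $\int m_j\Delta\varphi_j$ and to $\int{\rm div}\,Y_j$. Outside the tube and the sectors, exponential decay gives a contribution $O(1/R)$.

For $s\ge KH$ we are in the setting of Section~\ref{sec:cacc}, with $T=s/10$. Integrating in $t$ and using $|t|\le s$,
\[
\int_{-s}^sS:\nabla Z\,dt=-\sigma\,m_j\Delta\varphi_j+\sigma\,{\rm div}\,Y_j+O\Big(\frac s{R^2}\big(g+e^{-cs}\big)\Big).
\]
By \eqref{XH}, the integral of $g$ over $\{\rho\le s\le2\rho,\ |x-x_0|\le R\}$ is $\lesssim H^2R/\rho$. Each of the $O(\log(R/H))$ dyadic strips thus contributes an error $O(H^2/R)$. Finally, the terms of order zero cancel:
\[
\sum_j\int_{\{s>0\}}{\rm div}\,Y_j=-\int\xi\cdot\sum_je_j\,dx=0.
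\]
This proves the lemma when $|s_0|\le10R$.

If $|s_0|>10R$, the $\varphi_j$ vanish near the spine. On each page we take $Z=\psi(|t|/R)(\varphi_jn_j-t\nabla_p\varphi_j)$. The same computation, with $T=2R$, gives an error $O(H^2/R)$.
\end{proof}

\section{Selection of center and scale -- Proof of Proposition~\ref{slow}}
Suppose for contradiction that $\hh(z,r)/r^\eps$ is unbounded on $\R^3\times[1,\infty)$.

\textbf{Step 1.} The selection.\\
For each $k\ge1$, the penalized ratio $\hh(z,r)/(r^\eps+r/k)$ is at most $k$. Choose $z_k$ and $R_k\ge1$ at which it is at least half of its supremum, and put $h_k=\hh(z_k,R_k)$. These suprema tend to infinity, so $h_k\to\infty$ and $R_k\to\infty$. By \eqref{flat}, $h_k/R_k\to0$. By our choice,
\begin{equation}\label{sel}
\hh(z,r)\le2h_k\max\{(r/R_k)^\eps,\ r/R_k\}\qquad\text{for all }z\in\R^3,\ r\ge1.
\end{equation}

Pass to a subsequence along which $u(z_k+R_k\,\cdot)$ converges to a model $\Sigma_\infty$. This model is nontrivial, since $h_k>0$. Fix a point $o$ on a spine of $\Sigma_\infty$ and set $o_k=z_k+R_ko$.

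By \eqref{sel}, $u$ is $C2^lh_k$-close to some model in $B_{2^lR_k}(o_k)$. For fixed $l$ and large $k$, Lemma~\ref{comp} shows that this model has the same kind as $\Sigma_\infty$ in the concentric half ball. We compare the models for consecutive $l$ and add up the displacements. After a rigid motion depending on $k$, we obtain a fixed book $\Sigma$, with the origin on its spine, such that for each fixed $\Lambda\ge2$ and all large $k$,
\begin{equation}\label{grow}
u\text{ is }Ch_k\Lambda\log\Lambda\text{-close to }\Sigma\text{ in }B_{\Lambda R_k}.
\end{equation}
Moreover $B_{R_k}(z_k)\subset B_{\Lambda_0R_k}$ for a fixed $\Lambda_0$.

\textbf{Step 2.} The weak limit.\\
Let $F_i^k(p)=M_i(R_kp)/h_k$. By \eqref{L1} and \eqref{grow}, a subsequence converges as measures to a function $F_i$ with $|F_i(p)|\lesssim(1+|p|)\log(2+|p|)$. For a fixed test function $\varphi$, Lemma~\ref{lin} gives
\[
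\int F_i^k\Delta\varphi=O\Big(\frac{h_k}{R_k}\log\frac{R_k}{h_k}\Big)\to0.
\]
So $F_i$ is harmonic in $\R^2$, and hence affine. The parities built into $M_i$ force
\[
F_i=\alpha_i+\beta_ix+\gamma s,\qquad\sum_i\alpha_i=\sum_i\beta_i=0.
\]
Write $\alpha_i=v_0\cdot n_i$ and $\beta_i=v_1\cdot n_i$. Then the $F_i$ are the normal components on the pages of the infinitesimal rigid motion $v_0+xv_1-(y\cdot v_1)e_x+\gamma y^\perp$. Hence there are books $\Sigma_k'$ whose pages, in $B_{2\Lambda_0R_k}$, are the graphs $t=h_kF_i(p/R_k)$ up to an error $o(h_k)$.

\textbf{Step 3.} Uniform convergence.\\
Fix a small $\theta>0$, and cover $\Sigma\cap B_{(\Lambda_0+1)R_k}$ by boundedly many balls $B_{\theta R_k}(z)$ centered on $\Sigma$. By \eqref{sel}, in $B_{4\theta R_k}(z)$ the map $u$ is $C\theta^\eps h_k$-close to a model $\Sigma''$. Here $C$ is independent of $\theta$.

We compare $\Sigma''$ with $\Sigma$. If the model is triple and its spine meets $B_{3\theta R_k}(z)$, we use Lemma~\ref{comp}(i) with $r=4\theta R_k$. Otherwise we use (ii) with $r=3\theta R_k$. In both cases, each relevant page of $\Sigma''$ is the graph of an affine function $\ell_i=O(h_k)$.

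Let $D$ be a disc of radius $c\theta R_k$ on such a page, at distance comparable to $\theta R_k$ or more from the spine. On $D$, up to exponentially small terms,
\[
\sigma(m_i-\ell_i)=\int(t-\ell_i)\,e(u)\,dt+\ell_i\,g.
\]
By Proposition~\ref{basic}, the integral is $O((\theta^\eps h_k+1)(1+g))$. By \eqref{XH}, the average of $g$ on $D$ tends to zero. So the average of $|m_i-\ell_i|$ on $D$ is at most $C\theta^\eps h_k$ for large $k$.

By Step 2, the averages on $D$ of the affine functions $\ell_i$ and $h_kF_i(\cdot/R_k)$ then differ by at most $C\theta^\eps h_k$. We use three such discs in general position on each page. This shows that $\Sigma''$ is within $C\theta^\eps h_k$ of $\Sigma_k'$ in $B_{3\theta R_k/2}(z)$.

Together with \eqref{grow}, it follows that $u$ is $C\theta^\eps h_k$-close to $\Sigma_k'$ in $B_{\Lambda_0R_k}$. Hence $h_k=\hh(z_k,R_k)\le C\theta^\eps h_k$. For small $\theta$ this is a contradiction.\qed

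\section{Asymptotics along the pages -- Proof of Proposition~\ref{asy}}
We fix $\eps=1/24$ and assume that $u$ is not constant. Then $\Gamma\ne\emptyset$, by Proposition~\ref{basic}.

\subsection{One model for all centers}
\begin{lemma}\label{one}
There are a nontrivial model $\Sigma$ and a constant $A$ such that, for each point $o$ listed below,
\begin{equation}\label{good}
\text{for all }R\ge1,\ u\text{ is }AR^\eps\text{-close in }B_R(o)\text{ to the translate of }\Sigma\text{ with }o\text{ on its spine.}
\end{equation}
\begin{itemize}
\item If $\Sigma$ is planar, $o$ is any point of $\Gamma$.
\item If $\Sigma$ is triple, with spine parallel to the $x$-axis, $o$ is a suitable point of any given slice $\{x=x_0\}$.
\end{itemize}
\end{lemma}
\begin{proof}
\textbf{Step 1.} Going up.\\
Assume $0\in\Gamma$. For dyadic $r$, let $\Sigma_r$ be a model to which $u$ is $Cr^\eps$-close in $B_r$.

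Suppose that, for one sufficiently large $r$, the model $\Sigma_r$ is triple and its spine meets $B_{r/8}$. By Lemma~\ref{comp}(i), the same then holds for all larger $r$. If there is no such $r$, then for all large $r$ the model $\Sigma_r$ is planar in $B_{r/10}$ and passes within $Cr^\eps$ of $0$.

In both cases, consecutive models differ by a rigid motion with rotation angle $O(r^{\eps-1})$ and displacement $O(r^\eps)$ on $B_r$. Summing, we find $\Sigma$ such that $u$ is $CR^\eps$-close to $\Sigma$ in $B_R$ for all $R\ge1$.

\textbf{Step 2.} Going down.\\
Let $\Sigma$ be triple. Start at a radius $r\gg1+|x_0|$, with center at the point of the spine where $x=x_0$. Apply Proposition~\ref{slow} and Lemma~\ref{comp}(i) in this ball. Then move the center to the point of the new spine where $x=x_0$, and halve the radius. Repeat until the radius reaches a fixed large constant, and let $o$ be the last center.

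At radius $r$ the center moves by $O(r^\eps)$ and the model turns by $O(r^{\eps-1})$. Both sums are geometric. Hence the model at radius $r$ is tilted by $O(r^{\eps-1})$ from $\Sigma$, and its spine passes within $O(r^\eps)$ of $o$. This gives \eqref{good} below the starting radius. Step 1 gives it above.

If $\Sigma$ is planar, keep the center at $o\in\Gamma$ and use Lemma~\ref{comp}(ii).
\end{proof}

\subsection{Location of the pages}
\begin{lemma}\label{pages}
Assume \eqref{good} with $o=0$. There are constants $b_i$ with $\sum_ib_i=0$ and $|b_i|\le C$ such that the following holds. If $s$ is large and $D=D_{s/200}(x,s)$ with $|x|\le s$, then on page $i$
\[
X(D)\lesssim s^{-7/4},\qquad\int_{D\times(-s,s)}|u-U_i(t-b_i)|^2\lesssim s^{1/4},\qquad\sup_{D\times(-s,s)}|u-U_i(t-b_i)|\lesssim s^{-3/8}.
\]
The constants depend on $o$ only through $A$.
\end{lemma}
\begin{proof}
\textbf{Step 1.} Mean values.\\
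Let $\varrho_R$ be a radial mollifier supported in $D_R$. In the plane, $\varrho_R-\varrho_{2R}=\Delta[\varphi(\cdot/R)]$ for a fixed radial $\varphi\in C_c^\infty$. Put $H=C(R+|p|)^\eps$. Whenever $R\ge CH$, Lemma~\ref{lin} gives
\[
|\varrho_R*M_i(p)-\varrho_{2R}*M_i(p)|\lesssim H^3/R.
\]
So $\varrho_R*M_i(p)$ has a limit $b_i$ as $R\to\infty$. By \eqref{L1}, $|\nabla\varrho_R*M_i(p)|\lesssim R^{\eps-1}$ for large $R$, so the limit does not depend on $p$. Taking $p=0$ shows that $|b_i|\le C$. It also shows that $\sum_ib_i=0$, since $\sum_iM_i$ is odd in $s$.

From now on $H=Cs^\eps$. Summing over scales, for $p\in D_{s/10}(x,s)$ and $CH\le r\le s/10$,
\begin{equation}\label{mean}
|\varrho_r*m_i(p)-b_i|\lesssim H^3/r.
\end{equation}

\textbf{Step 2.} From the moment to the graph.\\
We use Section~\ref{sec:cacc} around $(x,s)$, with $T=s/10$. Let $D_{2r}\subset D_{T/2}$ with $r\ge H/\eta$, and take $f,d$ from Lemma~\ref{cacc}. Up to exponentially small terms,
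\[
\sigma(m_i-f)=\int(t-f)\,e(\bar u)\,dt+fg.
\]
Expand the energy of the slice around $U_f$. The term of order zero vanishes, by the normalization of $U$. Treating the region $|t|\ge CH$ by exponential decay, we get
\[
|m_i-f|\lesssim\|d\|_{H^1}+H\big(\|d\|_{H^1}^2+g\big)+e^{-cH}.
\]
By \eqref{lip} and \eqref{XH}, $\int_{D_{2r}}|m_i-f|\lesssim rH^{3/2}+H^4\lesssim rH^3$.

Fix a small $\theta$. If $r\ge C_\theta H$, the last bound and \eqref{mean} give $|\varrho_{\theta r}*f-b_i|\le C_\theta H^3/r$ on $D_{3r/2}$. Since $\|f-\varrho_{\theta r}*f\|_{L^2}\lesssim\theta r\|\nabla f\|_{L^2}$, we obtain
\begin{equation}\label{poin}
\int_{D_{3r/2}}|f-b_i|^2\le C\theta^2r^2X(D_{2r})+C_\theta H^6.
\end{equation}

\textbf{Step 3.} Decay of the excess.\\
Insert \eqref{poin} in \eqref{cac}. Choosing $\eta$ and then $\theta$ small, we find
\[
r^2X(D_r)\le\eta_0(2)\,r^2X(D_{2r})+CH^6.
\]
For the remaining radii $r\lesssim H$, this follows from \eqref{XH}. Lemma~\ref{abs} yields $X(D_{T/4})\lesssim H^6/s^2\lesssim s^{-7/4}$.

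Let $N(p)=\|\bar u(p,\cdot)-U_{b_i}\|_{L^2(\R)}$. Then $N\lesssim|f-b_i|+\|d\|_{L^2}$ and $|\nabla N|^2\le\tau$. So \eqref{lip} and \eqref{poin} give
\[
\int_{D_{T/8}}N^2\lesssim s^{1/4},\qquad\int_{D_{T/8}}|\nabla N|^2\lesssim s^{-7/4}.
\]
Ladyzhenskaya's inequality gives $\int_{D_{T/8}}N^4\lesssim s^{-3/2}$. The difference $u-U_{b_i}$ solves a linear system $\Delta w=Bw$ with $B$ bounded. It is therefore bounded pointwise by its $L^2$ norm on unit balls, and this is $\lesssim s^{-3/8}$.
\end{proof}

\subsection{Conclusion of the proof}
Suppose first that $\Sigma$ is planar. Then $\Gamma$ meets every line normal to $\Sigma$. Given a disc in the plane, choose $o\in\Gamma$ at a large distance $s$ from it, and a spine through $o$ such that the disc lies in $D_{s/200}(0,s)$. By Lemma~\ref{pages}, its excess is $\lesssim s^{-7/4}$. Letting $s\to\infty$, we see that $u$ depends only on $t$ and has one-dimensional energy $\sigma$. So $u$ is a translate of some $U_{ij}$.

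Suppose next that $\Sigma$ is triple. For each $x_0$, apply Lemma~\ref{pages} at the point $o$ given by Lemma~\ref{one}. Since $\sum_ib_i=0$, we have $b_i=v\cdot n_i$ for some $v\in\R^2$ with $|v|\le C$. So $u$ converges to the centered profiles $U_i$ along the pages of the book with spine through $o+v$.

The regions covered by Lemma~\ref{pages} for two values of $x_0$ overlap for all large $s$. Hence this book does not depend on $x_0$, and we take it to be ${\bf Y}$. Then all the points $o$ lie at bounded distance from the $x$-axis, and \eqref{asyeq} follows uniformly in $x_0$.

By \eqref{good}, every point of $\Gamma$ with $|y|$ large lies in one of the sectors $\{|t|\le s\}$. By \eqref{asyeq}, $|t|\le C$ at such a point. Thus $u$ is $C$-close to ${\bf Y}$.\qed

\section{Conclusion of argument}
\subsection{Exchanging two minimizers -- Proof of Proposition~\ref{tan}}
Let $u,V$ be bounded solutions in any dimension, and let $d=u-V$. Set
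\[
w_1=V+\chi d,\qquad w_2=u-\chi d,\qquad\psi=\chi(1-\chi).
\]
Expanding, we find pointwise that
\[
e(w_1)+e(w_2)-e(u)-e(V)=|\nabla\chi|^2|d|^2-\nabla(\psi d):\nabla d-\psi\,D^2W(V)[d,d]+O(\psi|d|^3).
\]
Now test the equation $\Delta d=D^2W(V)d+O(|d|^2)$ with $\psi d$. It shows that the second and third terms together integrate to $O(\int\psi|d|^3)$. Therefore
\begin{equation}\label{exch}
\int\big[e(w_1)-e(V)\big]+\int\big[e(w_2)-e(u)\big]\le\int|\nabla\chi|^2|d|^2+C\int\chi(1-\chi)|d|^3.
\end{equation}
In the setting of the proposition, the second integral is nonnegative because $u$ is a minimizer. The first is at least $\frac12\int|\partial_xw_1|^2$, because $V$ minimizes on each slice. Since $w_1=u$ on $\{\chi=1\}$, the result follows.\qed

\subsection{Proof of Theorem~\ref{main}}
By Propositions~\ref{asy} and~\ref{basic}, we may assume that (a) holds.

\textbf{Step 1.} A planar minimizer with the same asymptotics.\\
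By (a) and elliptic estimates, the $W^{1,1}$ norm of $u(x,\cdot)-u(0,\cdot)$ on $D_{\rho+1}\setminus D_{\rho-1}$ tends to zero as $\rho\to\infty$, uniformly in $x$. Let $\mu_\rho$ be the infimum of the planar energy in $D_\rho$ with boundary values $u(0,\cdot)$. Interpolating in $D_\rho\setminus D_{\rho-1}$, we see that every slice of $u$ has energy at least $\mu_\rho-o_\rho(1)$ in $D_\rho$.

Next we compare $u$ with a competitor in $(-L,L)\times D_{\rho+1}$. It equals a fixed almost optimal planar map in $D_\rho$, and it is interpolated to $u$ in $D_{\rho+1}\setminus D_\rho$ and near the two ends. Minimality gives
\[
\E(u,(-L,L)\times D_\rho)\le2L(\mu_\rho+o_\rho(1))+C_\rho.
\]
Combining the two bounds,
\[
\limsup_{L\to\infty}\frac1L\int_{(-L,L)\times D_\rho}|\partial_xu|^2\le o_\rho(1).
\]
The left side is nondecreasing in $\rho$, so it vanishes for every $\rho$. Hence some sequence of translates $u(x_k+\cdot\,,\cdot)$ converges in $C^2_{\rm loc}$ to a map $V$ independent of $x$. As a limit of minimizers, $V$ minimizes in $\R^3$. Comparison in long cylinders shows that it also minimizes in $\R^2$. It inherits (a) and \eqref{asyeq}.

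\textbf{Step 2.} The spindle.\\
For $a<b$, let $\chi$ be the truncation to $[0,1]$ of
\[
\frac{\min\{x-a,\ b-x\}-|y|}{1+|y|}.
\]
Then $|\nabla\chi|\lesssim(1+|y|)^{-1}$ on $\{0<\chi<1\}$. The part of this set where $1+|y|\sim\rho$ lies within distance $C\rho$ of one of the tips $(a,0)$, $(b,0)$. It is therefore covered by boundedly many sets $Q$ as in \eqref{asyeq}, together with a region where $d=u-V$ is exponentially small.

This part thus contributes at most $C(\rho^{-2+1/4}+\rho^{1/4-3/8})\lesssim\rho^{-1/8}$ to the right side of Proposition~\ref{tan}. Summing over dyadic $\rho$, we obtain for every $\rho_0\ge1$
\begin{equation}\label{final}
\int_{\{\chi=1\}}|\partial_xu|^2\le C\rho_0^{-1/8}+C_{\rho_0}\sup_{B_{C\rho_0}(a,0)\cup B_{C\rho_0}(b,0)}|u-V|^2.
\end{equation}
Taking $\rho_0=1$ and letting $a\to-\infty$, $b\to+\infty$ proves (b).

\textbf{Step 3.} The two ends.\\
By (b), every limit of translates of $u$ along $x_k\to\pm\infty$ is independent of $x$. As in Step 1, it is a planar minimizer satisfying (a) and \eqref{asyeq}.

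Suppose that the same $V$ is the limit along $a_k\to-\infty$ and along $b_k\to+\infty$. Apply \eqref{final} with this $V$ and with tips $a_k,b_k$. Letting $k\to\infty$ and then $\rho_0\to\infty$ gives $\partial_xu\equiv0$, so $u=V$. This proves (c).

For the last assertion, note that an isometry between two maps satisfying (a) must preserve the three labelled rays. It is therefore the identity. So uniqueness up to isometries implies that both ends have the same limit.\qed

\subsection{The quartic potential -- Proofs of Theorem~\ref{explicit} and Corollary~\ref{lines}}
\textbf{Step 1.} Completing the squares.\\
The potential \eqref{quartic} can be written as $W=\frac13|\bar u-u^2|^2+\frac23(1-|u|^2)^2$, and (H1) follows. For $u:\C\to\C$, with the complex derivatives $\partial,\bar\partial$, put
\[
\mathcal D(u)=\frac23\Big|\bar\partial u-\frac{\bar u-u^2}{\sqrt2}\Big|^2+\frac43\Big|\partial u-\frac{1-|u|^2}{\sqrt2}\Big|^2.
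\]
Recall that $|\nabla u|^2=2(|\partial u|^2+|\bar\partial u|^2)$ and $\det\nabla u=|\partial u|^2-|\bar\partial u|^2$. Expanding the squares gives
\begin{equation}\label{cal}
e(u)=\mathcal D(u)-\tfrac13\det\nabla u+\tfrac{2\sqrt2}3\,{\rm Re}\Big[\bar\partial\big(\tfrac12u^2\big)+\partial\big(2u-|u|^2u\big)\Big].
\end{equation}
The last two terms are null Lagrangians.

We have $\partial(y\cdot\omega^l)=\frac12\bar\omega^l$ and $\bar\partial(y\cdot\omega^l)=\frac12\omega^l$, and also $\omega^{2l}=\bar\omega^l$. Differentiating the formula for $V_*$, we find $\mathcal D(V_*)=0$. Hence $V_*$ is a minimizer in $\R^2$, and by slicing also in $\R^3$.

\textbf{Step 2.} Verification of (H2).\\
By symmetry, it suffices to consider curves $v=v_1+iv_2$ from $\bar\omega$ to $\omega$. Apply \eqref{cal} to $u(y)=v(y_2)$. The energy of $v$ equals a constant plus the integral of a positive definite quadratic form in the two expressions
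\[
1-|v|^2+\bar v-v^2\qquad\text{and}\qquad v'-\tfrac i{\sqrt2}\big(1-|v|^2-\bar v+v^2\big).
\]
The first has real part $(1-v_1)(1+2v_1)$, and it vanishes on the line $v_1=-\frac12$. On this line, the second vanishes exactly when $v_2'=\sqrt2(\frac34-v_2^2)$. So the minimizers are precisely the translates of the profile in Theorem~\ref{explicit}.

An element $w$ of the kernel makes the second variation vanish. It therefore annihilates the linearisations of both expressions. The first gives $w_1=0$. The second then gives a first order linear ODE for $w_2$, so the kernel is one-dimensional.

\textbf{Step 3.} Uniqueness of the junction.\\
Theorem~\ref{main} now applies. Let $V$ be a planar minimizer satisfying (a). After an isometry of the plane, $V$ and $V_*$ satisfy \eqref{asyeq} with the same book.

Apply \eqref{exch} in $\R^2$ to the pair $(V,V_*)$, with a cutoff $\chi$ between $D_\rho$ and $D_{2\rho}$. Using \eqref{cal} for the first integral and the minimality of $V$ for the second,
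\[
\int_{D_\rho}\mathcal D(V)\lesssim\rho^{-2-3/4}+\rho^{-3/4-3/8}\to0.
\]
So $\mathcal D(V)=0$. This system prescribes the full gradient $\nabla V$ as a smooth function of $V$. Hence $V$ is determined by its value at one point.

On large circles, $V$ is close to $V_*$, which is bounded away from $0$ and winds once around it. So $V$ has a zero $y_0$. Since $V_*(0)=0$, we conclude that $V=V_*(\cdot-y_0)$. Theorem~\ref{explicit} now follows from Theorem~\ref{main}.

\textbf{Step 4.} Triple lines.\\
Let $\eps_k\to0$, and let $z_k\in B_{1/2}$ be zeros of $u_{\eps_k}$. A subsequence of $u_{\eps_k}(z_k+\eps_k\,\cdot)$ converges in $C^3_{\rm loc}$ to a bounded entire minimizer that vanishes at $0$. The constants and the one-dimensional profiles never vanish, so the limit is an isometric copy of $V_*$.

The map $V_*$ vanishes only at $y=0$, where $\nabla V_*=I/\sqrt2$. By the implicit function theorem, the rescaled zero sets converge in $C^2$ to a straight line. This proves Corollary~\ref{lines}.\qed

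\begin{thebibliography}{CFFFS26}\small
\bibitem[ABG97]{ABG97} S. Alama, L. Bronsard, C. Gui, Stationary layered solutions in $\R^2$ for an Allen--Cahn system with multiple well potential, \emph{Calc. Var. PDE} 5 (1997).
\bibitem[AF15]{AF15} N. Alikakos, G. Fusco, Density estimates for vector minimizers and applications, \emph{Discrete Contin. Dyn. Syst.} 35 (2015).
\bibitem[AFS18]{AFS18} N. Alikakos, G. Fusco, P. Smyrnelis, \emph{Elliptic systems of phase transition type}, Birkh\"auser, 2018.
\bibitem[AG24]{AG24} N. Alikakos, Z. Geng, On the triple junction problem without symmetry hypotheses, \emph{Arch. Ration. Mech. Anal.} 248 (2024).
\bibitem[Bal90]{Bal90} S. Baldo, Minimal interface criterion for phase transitions in mixtures of Cahn--Hilliard fluids, \emph{Ann. Inst. H. Poincar\'e C} 7 (1990).
\bibitem[BGS96]{BGS96} L. Bronsard, C. Gui, M. Schatzman, A three-layered minimizer in $\R^2$ for a variational problem with a symmetric three-well potential, \emph{Comm. Pure Appl. Math.} 49 (1996).
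\bibitem[CFFFS26]{CFFFS26} H. Chan, X. Fern\'andez-Real, A. Figalli, E. Florit-Simon, J. Serra, Stable solutions of the Allen--Cahn equation in dimension three are one-dimensional, arXiv:2609.30194.
\bibitem[CFFS25]{CFFS25} H. Chan, X. Fern\'andez-Real, A. Figalli, J. Serra, Global stable solutions to the free boundary Allen--Cahn and Bernoulli problems in 3D are one-dimensional, preprint, 2025.
\bibitem[DHP24]{DHP24} G. De Philippis, A. Halavati, A. Pigati, Decay of excess for the abelian Higgs model, arXiv:2405.13953.
\bibitem[EG]{EG} L. C. Evans, R. Gariepy, \emph{Measure theory and fine properties of functions}, CRC Press, 1992.
\bibitem[EKNS20]{EKNS20} M. Eto, M. Kawaguchi, M. Nitta, R. Sasaki, Exact solutions of domain wall junctions in arbitrary dimensions, \emph{Phys. Rev. D} 102 (2020).
\bibitem[FCS80]{FCS80} D. Fischer-Colbrie, R. Schoen, The structure of complete stable minimal surfaces in 3-manifolds of non-negative scalar curvature, \emph{Comm. Pure Appl. Math.} 33 (1980).
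\bibitem[FS25]{FS25} E. Florit-Simon, J. Serra, On stable solutions to the Allen--Cahn equation with bounded energy density in $\R^4$, arXiv preprint, 2025.
\bibitem[Gen24]{Gen24} Z. Geng, Rigidity results for a triple junction solution of the Allen--Cahn system, preprint, 2024.
\bibitem[Gen26]{Gen26} Z. Geng, Classification of minimizing solutions to a two-dimensional Allen--Cahn system, arXiv:2607.19671.
\bibitem[GS08]{GS08} C. Gui, M. Schatzman, Symmetric quadruple phase transitions, \emph{Indiana Univ. Math. J.} 57 (2008).
\bibitem[KS03]{KS03} K. Kakimoto, N. Sakai, Domain wall junction in $N=2$ supersymmetric QED in four dimensions, \emph{Phys. Rev. D} 68 (2003).
\bibitem[LLW26a]{LLW26a} Y. Liu, T. Luo, K. Wang, J. Wei, Y. Wei, K. Wu, Stable De Giorgi conjecture of the Allen--Cahn equation in $\R^3$, arXiv:2609.21680.
\bibitem[LLW26b]{LLW26b} Y. Liu, T. Luo, K. Wang, J. Wei, Y. Wei, K. Wu, Sheeting property and rigidity for stable solutions to the Allen--Cahn equation, arXiv:2610.08499.
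\bibitem[Sav09]{Sav09} O. Savin, Regularity of flat level sets in phase transitions, \emph{Ann. of Math.} 169 (2009).
\bibitem[Sch02]{Sch02} M. Schatzman, Asymmetric heteroclinic double layers, \emph{ESAIM Control Optim. Calc. Var.} 8 (2002).
\bibitem[Sim93]{Sim93} L. Simon, Cylindrical tangent cones and the singular set of minimal submanifolds, \emph{J. Differential Geom.} 38 (1993).
\bibitem[Sim96]{Sim96} L. Simon, \emph{Theorems on regularity and singularity of energy minimizing maps}, Birkh\"auser, 1996.
\bibitem[Sim97]{Sim97} L. Simon, Schauder estimates by scaling, \emph{Calc. Var. PDE} 5 (1997).
\bibitem[SS24]{SS24} E. Sandier, P. Sternberg, Allen--Cahn solutions with triple junction structure at infinity, \emph{Comm. Pure Appl. Math.} 77 (2024).
\bibitem[Tay76]{Tay76} J. Taylor, The structure of singularities in soap-bubble-like and soap-film-like minimal surfaces, \emph{Ann. of Math.} 103 (1976).
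\bibitem[Wan17]{Wan17} K. Wang, A new proof of Savin's theorem on Allen--Cahn equations, \emph{J. Eur. Math. Soc.} 19 (2017).
\end{thebibliography}
\end{document}
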